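# A Resistance Criterion for the Delocalized Phase of Random Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N\times N$ Hermitian random matrices with independent centered entries whose variances form an arbitrary doubly stochastic matrix $S$. To the random walk generated by $S$ we attach a single number $R$, a resistance. We prove that $R\le(\log N)^{-C}$ implies complete delocalization, quantum unique ergodicity and Wigner–Dyson statistics in the bulk spectrum. The entries may be real or complex, with general distributions having stretched exponential tails. For band matrices of width $W$, the condition holds if $W\ge\sqrt N(\log N)^C$ in dimension one, and if $W\ge(\log N)^C$ in every higher dimension. This extends the results of Erdős and Riabov, which concern one-dimensional profiles with $W\ge N^{1/2+\varepsilon}$. The proof regards the squared moduli of the resolvent entries as a Markov kernel and follows its Dirichlet form along a flow that resamples the matrix entries.

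## 1. Introduction

### 1.1 General background

A disordered quantum system is expected to be delocalized when its conductance is large. Its eigenvectors are then spread over the whole space, and its eigenvalues repel each other as in the Gaussian ensembles. For random band matrices of width $W$ on a $d$-dimensional torus with $N$ sites, this principle predicts the thresholds $W\sim\sqrt N$ for $d=1$, $W\sim\sqrt{\log N}$ for $d=2$, and $W\sim1$ for $d\ge3$ [12].

The principle does not refer to any geometry, but the known proofs do. They rest on decay and regularity estimates for the diffusion kernel, and each class of variance profiles has required its own analysis. We give a proof that uses only the resistance.

### 1.2 Informal description of the main results

Let $S_{ab}=\mathbb E|H_{ab}|^2$ be doubly stochastic, and let

$$R=\max_{a,b}S_{ab}+\max_x\sum_{n\ge2}\Big((S^n)_{xx}-\frac1N\Big).$$

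Suppose that $R\le(\log N)^{-C}$. Up to powers of $\log N$, we show that the bulk eigenvectors satisfy

$$|\langle\mathbf v,\mathbf u_i\rangle|^2\lesssim\frac1N,\qquad \Big|\langle\mathbf u_i,A\mathbf u_i\rangle-\frac1N\operatorname{Tr}A\Big|\lesssim\sqrt R\,\|A\|$$

for deterministic unit vectors $\mathbf v$ and diagonal matrices $A$. We also show that the local eigenvalue statistics are those of the GOE or GUE. If $S$ is almost bipartite, a neighborhood of zero is excluded from the bulk.

For band matrices, $R$ is at most of order $N/W^2$, $W^{-2}\log N$ and $W^{-d}$ in dimensions $1$, $2$ and $d\ge3$. All three predicted thresholds are therefore reached up to a power of $\log N$. The same theorem covers power-law profiles and random weights on any regular expander of sufficiently large polylogarithmic degree.

### 1.3 Informal description of the main methods

Let $G=(H-z)^{-1}$ and $P_{xy}=|G_{xy}|^2$. Along the characteristic flow [7, 16, 20], $P$ approximately solves a Riccati equation whose low modes are unstable. By the Ward identity, $P$ has equal row and column sums, so it defines a graph Laplacian $L$. We measure the error in $L$ *relative to its own Dirichlet form*. In this norm the linearized flow is a contraction for every $S$.

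The Dirichlet form is $\frac12\|[G,f]\|_{\rm HS}^2$. Every error term can be written through the commutator $[G,f]$, so the estimates close without longer resolvent chains. A matrix martingale inequality makes them uniform in $f$, and a Nash-type inequality then shows that the columns of $G$ spread out. The choice of norm is inspired by spectral sparsification of graphs [17, 18].

The matrix evolves by resampling its entries. This preserves its law, so no Gaussian component has to be removed afterwards. Henheik and Knowles [14] used a different jump process for the same purpose on Erdős–Rényi graphs.

### 1.4 History and related results

For general $S$, the local law of [5] reaches spectral scales slightly above $\max S_{ab}$. Yau and Yin [22] proved delocalization and universality for a one-dimensional Gaussian block model with $W\ge N^{1/2+\varepsilon}$. Erdős and Riabov [7] treated the same range for general entries and a large class of one-dimensional profiles. Gaussian models with $d\ge2$ and $W\ge N^\varepsilon$ were treated in [3, 4], and further profiles in [9, 10]. For $d=1$ and $W^2\ll N$, localization and Poisson statistics were proved in [2, 11].

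Two recent works remove the factor $N^\varepsilon$ for complex Gaussian block models. Ghosal and Remy [13] prove quantum unique ergodicity for $d=1$ whenever $W^2/N\to\infty$, and they describe the critical regime. Lai and Yang [15] prove delocalization for $d=2$ and $W\ge(\log N)^{1+\varepsilon}$, also without long chains. For these two models, their thresholds are sharper than ours.

### 1.5 Notations and conventions

An event holds *with very high probability* (w.v.h.p.) if, for every $D$, its probability exceeds $1-N^{-D}$ for large $N$. Constants in $\lesssim$ may depend on the bulk parameter $\kappa$.

Given the parameter $\varphi$ of Definition 2.1, we write $X\preceq Y$ or $X=\mathcal O(Y)$ if $|X|\le\varphi^CY$ for large $N$. Here $C$ is an absolute constant. It never depends on exponents that are still to be chosen.

The norm $\|\cdot\|$ is the Euclidean or operator norm, and $\langle A\rangle=N^{-1}\operatorname{Tr}A$. Inside a resolvent chain or a commutator, a vector $f$ stands for the diagonal matrix with entries $f_a$. The diagonal matrix with entries $(S_{xa})_a$ is denoted by $S^x$. Moduli and products of vectors are taken entrywise.

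## 2. Definition of the model, control parameters

**Definition 2.1.** Let $S$ be a symmetric matrix with nonnegative entries and row sums one. Let $H=H^*$ have entries $H_{ab}=\sqrt{S_{ab}}\,h_{ab}$, where the $h_{ab}$, $a\le b$, are independent and centered, with $\mathbb E|h_{ab}|^2=1$. We fix $\varphi=\varphi_N\ge\log N$ such that, for every $D$ and large $N$,

$$\max_{a,b}\mathbb E\,|h_{ab}|^2\,\mathbf 1(|h_{ab}|>\varphi)\le N^{-D}.\tag{2.1}$$

For stretched exponential tails, $\varphi$ can be a power of $\log N$. If all moments are bounded, as in [7], then $\varphi=N^\xi$ is allowed for every $\xi>0$. We set $\sigma=\max\sqrt{S_{ab}}$.

For $z=E+i\eta$ with $\eta>0$, let $m$ solve $z=-m-1/m$ with $\operatorname{Im}m>0$. Define

$$u=|m|^2,\qquad\theta=\frac u{1-u}=\frac{\operatorname{Im}m}\eta,\qquad\bar P=\frac u{1-uS},\qquad\Theta=S\bar P,\qquad\mathcal R(z)=\max_{x,y}\Theta_{xy}.$$

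The Neumann series gives $\mathcal R\ge u\sigma^2$ and $\mathcal R\ge\theta/N$.

**Definition 2.2 (Resistance).** Let $\Pi$ be the projection onto the vectors with zero sum. Set $\Gamma=S^2(1-S)^{-1}\Pi$ and $R=\sigma^2+\max_x\Gamma_{xx}$. If $S$ is reducible, set $R=\infty$.

We have $0\le\Theta-uS\le\Gamma+\theta(1-\Pi)$ as quadratic forms, and $N\sigma^2\ge1$. Hence

$$\mathcal R(z)\le R+\theta/N,\qquad\|\Theta\Pi\|\le1+\operatorname{Tr}\Gamma\le NR.\tag{2.2}$$

Let $\lambda_-=\min(0,\min\operatorname{Spec}S)$ and fix $\kappa>0$. The spectral domain $\mathbb D_\kappa$ consists of all $z$ with $|m|\ge1/4$ and

$$\big|1-\lambda\,m^2/|m|^2\big|\ge\kappa\qquad\text{for all }\lambda\in[\lambda_-,1].\tag{2.3}$$

The *bulk* $I_\kappa$ consists of the $E\in(-2,2)$ for which $m(E+i0)$ satisfies (2.3). For small $\kappa$, it contains any given compact subset of $(-2,2)\setminus\{0\}$. If $\lambda_-$ stays away from $-1$, it contains any given compact subset of $(-2,2)$. Some restriction at zero is needed, since for bipartite $S$ the spectrum of $H$ is symmetric.

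**Proposition 2.3 (Examples).**

(i) *On $(\mathbb Z/n\mathbb Z)^d$, let $1\le W\le n/4$. Suppose that $S_{xy}\lesssim W^{-d}$ for all $x,y$, and that $S_{xy}\gtrsim W^{-d}$ for $|x-y|_\infty\le W$. Then $1+\lambda_-\gtrsim1$ and*

$$R\lesssim N/W^2\quad(d=1),\qquad R\lesssim W^{-2}\log N\quad(d=2),\qquad R\lesssim W^{-d}\quad(d\ge3).$$

(ii) *If in addition $d=1$ and $S_{xy}\gtrsim W^{-1}(1+|x-y|/W)^{-1-\alpha}$, then $R\lesssim W^{-1}\log N$ for $0<\alpha\le1$, and $R\lesssim N^{\alpha-1}W^{-\alpha}$ for $1<\alpha<2$.*

(iii) *If the second largest eigenvalue of $S$ is at most $1-\gamma$, then $R\le\sigma^2(1+1/\gamma)$.*

No translation invariance, smoothness or decay is assumed. The proof is in Section 10.

## 3. Main results

Let $H$ be as in Definition 2.1, with eigenvalues $\lambda_i$ and orthonormal eigenvectors $\mathbf u_i$. Recall that $P_{xy}=|G_{xy}|^2$.

**Theorem 3.1 (Local law).** *There are absolute constants $C_1$ and $C_0>2C_1$ with the following property. For deterministic unit vectors $\mathbf v,\mathbf w$, w.v.h.p.,*

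$$|\langle\mathbf w,(G-m)\mathbf v\rangle|\le\varphi^{C_1}\sqrt{\mathcal R(z)},\qquad\|P-\bar P\|\le\varphi^{-3}\theta,$$

*simultaneously for all $z\in\mathbb D_\kappa$ with $\mathcal R(z)\le\varphi^{-C_0}$.*

For a diagonal matrix $A$, put $\|A\|_R=\langle|A|\rangle+\|A\|/(NR)$. This is at most $2\|A\|$.

**Theorem 3.2 (Delocalization and quantum unique ergodicity).** *There are absolute constants $C,C'$ such that, if $R\le\varphi^{-C'}$, the following hold w.v.h.p. for all $\lambda_i,\lambda_j\in I_\kappa$.*

(i) *For a deterministic unit vector $\mathbf v$, we have $|\langle\mathbf v,\mathbf u_i\rangle|^2\le\varphi^C/N$.*

(ii) *For a deterministic diagonal matrix $A$,*

$$\big|\langle\mathbf u_i,A\mathbf u_j\rangle-\delta_{ij}\langle A\rangle\big|\le\varphi^C\big(1+N|\lambda_i-\lambda_j|\big)\sqrt R\,\|A\|_R.$$

Part (i) follows from Theorem 3.1 and (2.2), since $|\langle\mathbf v,\mathbf u_i\rangle|^2\le\eta\operatorname{Im}\langle\mathbf v,G(\lambda_i+i\eta)\mathbf v\rangle$ with $\eta=2\varphi^{C_0}/N$. Part (ii) is proved in Section 8.

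**Theorem 3.3 (Wigner–Dyson universality).** *Let $H$ be real ($\beta=1$), or complex with $\mathbb Eh_{ab}^2=0$ for $a\ne b$ ($\beta=2$). There is an absolute constant $C''$ such that, if $R\le\varphi^{-C''}$, $E\in I_\kappa$ and $\rho=\sqrt{1-E^2/4}$, then*

$$\sum_i\delta_{N\rho(\lambda_i-E)}$$

*converges in distribution, in the vague topology, to the $\mathrm{Sine}_\beta$ process of intensity $1/\pi$.*

The proof, in Section 9, uses a convergence criterion of Bourgade and Huang [1].

**Remark 3.4 (A logarithm is necessary).** The condition $R\to0$ does not suffice. Take $d=3$ and let $S$ be uniform on cubes of side $2W+1$, with $W$ maximal subject to $(2W+1)^3\le\frac12\log_2N$. Then $R\lesssim1/\log N$. Let $h_{ab}$ equal $0$ with probability $\frac12$, and $\pm\sqrt2$ with probability $\frac14$ each. A row of $H$ vanishes with probability at least $N^{-1/2}$, and rows at mutual distances greater than $W$ are independent. Thus, with probability tending to one, $0$ is an eigenvalue of diverging multiplicity and has coordinate eigenvectors.

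We close with a comparison to [7]. For $d=1$, Theorems 3.2 and 3.3 replace the margin $N^\varepsilon$ by a power of $\varphi$ and drop the decay and regularity assumptions on $S$. For $i=j$, Theorem 3.2(ii) gives the same rate $\sqrt N/W$. All other geometries lie outside the scope of [7]. We do not recover its laws for long resolvent chains, or its bounds on overlaps at distant energies. Our logarithmic exponents are not optimized.

## 4. The resampling flow

### 4.1 Setup

We may assume that $|h_{ab}|\le\varphi$. Indeed, let $\delta>0$ be the expectation in (2.1) for an entry $h$, and let $h_0=h\mathbf 1(|h|\le\varphi)$. The number $\mu=-(1-\delta)\mathbb Eh_0/\delta$ satisfies $|\mu|\le1/\varphi$. Replace $h$ by $h_0$ with probability $1-\delta$, and by $\mu\pm(2-\delta-|\mu|^2)^{1/2}$ with probability $\delta/2$ each. This preserves the mean and the variance, changes $\mathbb Eh^2$ by $O(\delta)$, and leaves $H$ unchanged w.v.h.p.

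Fix $z_*\in\mathbb D_\kappa$ with $\mathcal R:=\mathcal R(z_*)\le\varphi^{-C_0}$. Let $m_t$ have the same argument as $m(z_*)$, with $u_t=|m_t|^2=\varphi^{-12}e^t$. Put $z_t=-m_t-1/m_t$. We consider $t\in[t_-,t_*]$, where $z_{t_*}=z_*$ and $u_{t_-}=N^{-4}$. Time subscripts are usually omitted. We have

$$\dot z=-\frac z2-m,\qquad\dot\theta=\theta(1+\theta),\qquad\dot{\bar P}=\bar P+\bar PS\bar P,\qquad\int_{t_-}^{t_*}(1+\theta)\,dt\le5\log N.\tag{4.1}$$

For $t\ge0$, condition (2.3) gives $1\preceq u\le\theta$ and $\|G\|\le\eta^{-1}\preceq\theta$. Negative times are used only for the isotropic law.

For each *edge* $e=\{a,b\}$, including $a=b$, replace $H_{ab}$ by an independent copy at rate $\frac12$. This defines a stationary process $H_t$, and from now on $G=(H_t-z_t)^{-1}$. Given the clocks, each state of the process has the law of $H$, and w.v.h.p. there are at most $N^3$ states. Hence *a property that holds w.v.h.p. for $H$ holds w.v.h.p. for all $H_t$ simultaneously.*

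Write $S_e=S_{ab}$. Let $\Delta$ be the increment of $H$ in a jump, and let $\nu$ be its rate measure, summed over the edges. A prime denotes the value after the jump. The generator is $\mathcal LF=\partial_tF+\int(F'-F)\,d\nu$, and

$$\int\Delta\,d\nu=-\frac H2,\qquad\hat S_{ab}:=\int|\Delta_{ab}|^2d\nu=\frac{S_{ab}+|H_{ab}|^2}2.$$

Let $\hat d$ be the diagonal matrix of the row sums of $\hat S$. Let $\tau=\Delta(1+G\Delta)^{-1}$, which is supported on $e\times e$. Since $GHG=G+zG^2$, we have the exact identities

$$G'=G-G\tau G,\qquad\mathcal LG=\frac G2+GVG,\qquad V:=-m-\int(\tau-\Delta)\,d\nu.\tag{4.2}$$

Finally, set

$$Y=GG^*=\frac{\operatorname{Im}G}\eta,\qquad\Lambda=\max_{x,y}|(G-m)_{xy}|,\qquad\Upsilon=\max_{x,y}(SP)_{xy},\qquad\Omega=u_{t_*}^{-1}-S.$$

### 4.2 Three lemmas

The following lemmas are proved in Section 7.

**Lemma 4.1 (Static estimates).** *W.v.h.p., for all $t\in[t_-,t_*]$:*

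(a) *$\|H\|\le\varphi^2$, and*
$$\|\hat d-1\|+\|\hat S-S\|+\big\|\Omega^{-1/2}\big((\hat d-\hat S)-(1-S)\big)\Omega^{-1/2}\big\|\preceq\sigma.$$

(b) *If $\Lambda\le\min(|m|/2,\varphi^{-7})$, then $\Lambda\le\varphi^6(\Upsilon+\sigma^2)^{1/2}$.*

We work on this event. For $t\le0$, the identity $G=m-m(H+m)G$ and part (b) give

$$\|G-m\|\le4\varphi^2|m|^2\le4\varphi^{-4}|m|,\qquad\Upsilon\le\sigma^2,\qquad\Lambda\le2\varphi^6\sigma.\tag{4.3}$$

**Lemma 4.2 (One jump).** *Suppose that $\Lambda\le\Psi$ for some $\Psi\in[\sigma,\varphi^{-7}]$. Then*

$$\|\tau\|\preceq S_e^{1/2},\quad\tau=\Delta-m\Delta^2+\mathcal O(\Psi S_e),\quad|V_{ab}|\preceq\Psi(\delta_{ab}+S_{ab}),\quad\|V\|\preceq\Psi.\tag{4.4}$$

*For vectors $\psi,w$, put $p=|\psi|^2$ and $\hat p=\int|\tau\psi|^2d\nu$. Then*

$$\hat p_a\preceq(Sp)_a+\sigma^2p_a,\qquad\|\hat p-Sp\|\preceq\sigma\|p\|,\qquad\int|\langle w,\tau\psi\rangle|^2d\nu\le2\|\hat p\|_\infty\|w\|^2.\tag{4.5}$$

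*If $t\ge0$, $\psi$ is a column of $G$, and $B$ is any matrix, then*

$$Y_{ab}=\theta\delta_{ab}+\mathcal O(\Psi\theta),\qquad\|p\|_1+\|\hat p\|_1\preceq\theta,\qquad\|Sp\|_\infty+\|\hat p\|_\infty\preceq\Psi^2,\tag{4.6}$$

$$\|G\sqrt{S^x}\|^2\preceq\Psi\theta,\qquad\sum_{a,b}S_{ab}|(BG)_{ab}|^2\preceq\Psi\theta\|B\|_{\rm HS}^2.\tag{4.7}$$

*The same holds with $G,\tau,V,m$ replaced by their adjoints.*

**Lemma 4.3 (Propagation).** *Let $F(t,H)$ be a smooth function with values in matrices of size at most $N^2$, and let $J=F'-F$. Let $\epsilon>0$, $\lambda_t\ge0$ and the matrices $0\le D_1(t),D_2(t)\le1+\theta_t$ be deterministic. Fix $t_0\ge t_-$. W.v.h.p., for every $t\in[t_0,t_*]$ such that*

$$\|\mathcal LF+D_1F+FD_2\|\le\lambda\|F\|+\epsilon(1+\theta),$$

$$\Big\|\int JJ^*d\nu\Big\|+\Big\|\int J^*J\,d\nu\Big\|\le\epsilon^2(1+\theta),\qquad\sup_\Delta\|J\|\le\epsilon$$

*hold on $[t_0,t)$, we have $\|F_t\|\le(\|F_{t_0}\|+\varphi^4\epsilon)\exp\int_{t_0}^t\lambda$.*

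We call the three hypotheses the *drift*, *variance* and *jump* bounds.

### 4.3 The two key propositions

Both the $x$-th row and the $x$-th column of $P$ sum to $Y_{xx}$. Define

$$L=\operatorname{diag}(Y_{xx})-P,\qquad\bar L=\theta-\bar P=\theta(1-S)\bar P,\qquad Q=\theta\,\Omega\bar P,$$

$$X=Q^{-1/2}(\bar L-L)Q^{-1/2}.$$

Thus $Q$ is a strictly positive version of $\bar L$. For $t\ge0$ and $x\in\mathbb R^N$,

$$\bar L\le Q\le\theta,\qquad\theta\Omega\preceq Q,\qquad\|Q^{-1/2}x\|^2\preceq\theta^{-1}\|x\|^2+\theta^{-2}\mathcal R\|x\|_1^2.\tag{4.8}$$

The first two relations hold as quadratic forms and follow by functional calculus. The third is our Nash inequality. To see it, note that $\bar P^{-1}\le\Omega+\theta^{-1}$, so $Q^{-1}\le\theta^{-1}+\theta^{-2}\Omega^{-1}$. Moreover, $\Omega^{-1}=u_{t_*}(1+\Theta_{t_*})$.

Let $4\sqrt{\mathcal R}\le\Psi\le\varphi^{-7}$, so that $\sigma\le\Psi$. Define the stopping time

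$$\zeta=t_*\wedge\inf\{t\ge0:\ \Lambda_t>\Psi\ \text{ or }\ \|X_t\|>\varphi^{-3}\}.$$

**Proposition 4.4 (Dirichlet form).** *W.v.h.p., $\|X_t\|\le O(\varphi^{-4})+\mathcal O(\Psi^{1/2})$ for all $t\in[0,\zeta]$.*

**Proposition 4.5 (Spreading).** *W.v.h.p., $\Upsilon_t\preceq\Psi\sqrt{\mathcal R}+\Psi^{5/2}$ for all $t\in[0,\zeta]$.*

### 4.4 Proof of Theorem 3.1

Take $\Psi=\varphi^c\sqrt{\mathcal R}$. We choose first $c$ and then $C_0$ large. A jump changes $\Lambda$ by $\mathcal O(\sigma)$, so $\Lambda\le\varphi^{-7}$ on $[0,\zeta]$. Lemma 4.1(b) and the two propositions give, on $[0,\zeta]$,

$$\Lambda^2\preceq(\varphi^{-c}+\Psi^{1/2})\Psi^2,\qquad\text{hence}\qquad\Lambda\le\frac\Psi2,\qquad\text{and}\qquad\|X\|\le\frac{\varphi^{-3}}2.$$

By right continuity, $\zeta=t_*$. The bound on $P-\bar P$ now follows from $Q\le\theta$ and (4.6). In view of (4.3), we also have $\Lambda\le\Psi$ on all of $[t_-,t_*]$.

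For the isotropic bound, let $v,w$ range over $\mathbf v,\mathbf w$ and the coordinate vectors. Put $F=\langle w,(G/m-1)v\rangle$. By (4.3), $|F|\le\Psi$ at time $t_-$. Stop when one of these quantities exceeds $1$ in modulus.

Before that time, $\|Gv\|^2=\|G^*v\|^2\le2|m|/\eta\lesssim u(1+\theta)$. By (4.2) and (4.4), the drift of $F$ is $\mathcal O(\Psi(1+\theta))$ and its jumps are $\mathcal O(\sigma)$. By (4.5), its variance is

$$\preceq(1+\theta)\Big(\sigma^2+\min\big\{\|S|Gv|^2\|_\infty,\ \|S|G^*w|^2\|_\infty\big\}\Big).$$

If $w$ is a coordinate vector, the minimum is $O(\Psi^2)$, and Lemma 4.3 gives $|F|\preceq\Psi$. This implies $\|S|Gv|^2\|_\infty\preceq\Psi^2$ for every $v$ in our family. A second application gives $|F|\preceq\Psi$ for all pairs, so the process is never stopped.

Since $H_{t_*}$ has the law of $H$, the theorem holds at $z_*$. All quantities are $N^{O(1)}$-Lipschitz in $z$, so a union bound over a fine net completes the proof. ∎

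## 5. The Dirichlet form: Proof of Proposition 4.4

### 5.1 Preliminaries

Let $0\le t<\zeta$ and $f,g\in\mathbb R^N$. Write $Q(f)=\langle f,Qf\rangle$, $\tilde P=\theta-L$, and

$$L(g,f)=\langle g,Lf\rangle=\operatorname{Tr}(gfY)-\operatorname{Tr}(gGfG^*).$$

Replacing $G$ by $G^*$ transposes $L$. Set

$$C_f=[G,f],\qquad A=GfG^*,\qquad\alpha=C_fG^*=A-fY.$$

Then $\alpha_{aa}=-(Lf)_a$. By the definition of $\zeta$,

$$\|C_f\|_{\rm HS}^2=2L(f,f)\le4Q(f).\tag{5.1}$$

For $e=\{a,b\}$, define

$$r_e^2=\sum_{j\in e}\|\mathbf e_j^*C_f\|^2+\theta(f_a-f_b)^2,\qquad k_e=|\alpha_{ab}|+|\alpha_{ba}|+\Psi\theta^{1/2}r_e.$$

From (4.6)–(4.8) and (5.1),

$$\sum_eS_er_e^2\preceq Q(f),\qquad\sum_eS_ek_e^2\preceq\Psi\theta\,Q(f),\qquad\|Lf\|^2\preceq\theta\,Q(f).\tag{5.2}$$

None of $Lf,\alpha,r_e,k_e$ changes when a constant is added to $f$. If the constant is chosen so that $f_a=0$, then for $i,j\in e$,

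$$\|\mathbf e_j^*Gf\|\preceq r_e,\qquad\theta|f_j|+|A_{ij}|+|\alpha_{ij}|\preceq\theta^{1/2}r_e,\qquad A_{ij}=\delta_{ij}(\tilde Pf)_j+\mathcal O(k_e).\tag{5.3}$$

The same bounds hold with $(G,f,A,L)$ replaced by $(G^*,g,B,L^T)$, where $B=G^*gG$. We denote the corresponding quantities by $\tilde r_e,\tilde k_e$.

### 5.2 The drift

**Lemma 5.1.** *We have $\mathcal L\tilde P=\tilde P+\tilde PS\tilde P+\mathcal E$, where $\|Q^{-1/2}\mathcal EQ^{-1/2}\|\preceq\Psi^{1/2}\theta$.*

*Proof.* **Step 1: an exact identity.** Let $U=1-2i\eta G^*$. This matrix is unitary, and $UG=GU=G^*$. From (4.2) and $\partial_t\eta^{-1}=(\frac12+\theta)\eta^{-1}$, we get

$$\mathcal LL(g,f)=L(g,f)+\theta\operatorname{Tr}(gfY)+\eta^{-1}\operatorname{Im}\operatorname{Tr}(VGfUgG)-\int\operatorname{Tr}(\tau A\tau^*B)\,d\nu.$$

Substituting $Gf=C_f+fG$ and $gG=Gg-C_g$ gives

$$GfUgG=-C_fUC_g+Z,\qquad Z:=Ag+fB-fYg.$$

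Here $\operatorname{Tr}Z=\operatorname{Tr}(gfY)-2L(g,f)$. Insert the definition of $V$ into $\operatorname{Tr}(VZ)$. The terms $\theta\operatorname{Tr}(gfY)$ cancel, and we obtain

$$\mathcal LL(g,f)=(1+2\theta)L(g,f)-\eta^{-1}\operatorname{Im}\operatorname{Tr}(VC_fUC_g)-\int I\,d\nu,\tag{5.4}$$

$$I:=\eta^{-1}\operatorname{Im}\operatorname{Tr}\big((\tau-\Delta)Z\big)+\operatorname{Tr}(\tau A\tau^*B).$$

Normalize so that $Q(f)=Q(g)=1$. By (4.4) and (5.1), the middle term in (5.4) is $\mathcal O(\Psi\theta)$.

**Step 2: removing constants.** If $\Delta\ne0$, then $\tau=(\Delta^{-1}+G|_{e\times e})^{-1}$ on the block $e\times e$. Therefore

$$\operatorname{Im}\tau=-\eta\,\tau Y\tau^*=-\eta\,\tau^*Y\tau.$$

For $f\equiv1$ we have $A=Y$ and $Z=B$, so $I=0$. Likewise, $I=0$ for $g\equiv1$. Since $I$ is bilinear, we may assume $f_a=g_a=0$, *separately for each edge* $e=\{a,b\}$.

**Step 3: the leading term.** Only the $e\times e$ blocks enter $I$. Replace $\tau-\Delta$ by $-m\Delta^2$ in its first term, and $\tau$ by $\Delta$ in its second. Replace $Y$ by $\theta$, and replace $A,B$ by the diagonal matrices with entries $A_j=(\tilde Pf)_j$ and $B_j=(\tilde P^Tg)_j$. Call the result $I_0$. By (4.4), (4.6) and (5.3),

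$$|I-I_0|\preceq S_e\theta^{1/2}(k_e\tilde r_e+r_e\tilde k_e).$$

Thus $\int|I-I_0|\,d\nu\preceq\Psi^{1/2}\theta$ by (5.2). Next,

$$\theta(A_jg_j+f_jB_j-\theta f_jg_j)=A_jB_j-(Lf)_j(L^Tg)_j.$$

It follows, also when $a=b$, that

$$I_0=|\Delta_{ab}|^2\Big[\sum_{j\in e}(Lf)_j(L^Tg)_j-(A_a-A_b)(B_a-B_b)\Big].$$

This expression is again invariant under adding constants to $f$ and $g$. We can therefore sum it over the edges:

$$\int I_0\,d\nu=\langle g,L\hat dLf\rangle-\langle g,\tilde P(\hat d-\hat S)\tilde Pf\rangle.$$

By (4.8) and (5.2), $\|Lf\|^2+\|\Omega^{1/2}\tilde Pf\|^2\preceq\theta$, and likewise for the transposed quantities with $g$. Lemma 4.1(a) allows us to replace $\hat d$ by $1$ and $\hat d-\hat S$ by $1-S$, with error $\mathcal O(\sigma\theta)$. Up to the stated error, we have shown that

$$\mathcal LL=(1+2\theta)L-L^2+\tilde P(1-S)\tilde P.$$

Substituting $L=\theta-\tilde P$ and $\dot\theta=\theta+\theta^2$ proves the lemma. ∎

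### 5.3 Variance and jumps

For a jump on $e=\{a,b\}$, the vector $x=(L'-L)f$ has entries

$$x_w=-\eta^{-1}\operatorname{Im}(G\tau Gf)_{ww}+2\operatorname{Re}(G\tau A)_{ww}-(G\tau A\tau^*G^*)_{ww}.\tag{5.5}$$

The rows with indices in $e$ of $\eta^{-1}Gf$, $A$ and $A\tau^*G^*$ have norms $\preceq\theta\max_{j\in e}\|\mathbf e_j^*Gf\|$. Hence there is a vector $y$ such that

$$|x_w|\le S_e^{1/2}\sum_{i\in e}|G_{wi}|\,y_w,\qquad\|y\|\preceq\theta\max_{j\in e}\|\mathbf e_j^*Gf\|.\tag{5.6}$$

Adding a constant to $f$ does not change $x$. Choose it so that $f_a=0$. Then (5.3) and (5.6) give

$$\|x\|_1\preceq S_e^{1/2}\theta^{3/2}r_e,\qquad\sum_{w\notin e}x_w^2\preceq S_e\Psi^2\theta^2r_e^2.$$

For $w=a$, the first term of (5.5) vanishes. Moreover, $|(G\tau)_{aa}|\preceq\Psi S_e^{1/2}$ if $a\ne b$, and $|A_{ba}|=|\alpha_{ab}|$. Thus $|x_a|\preceq S_e^{1/2}k_e$. The same bound holds for $x_b$, by choosing $f_b=0$ instead. Now (4.8) and (5.2) yield

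$$\int\|Q^{-1/2}x\|^2d\nu\preceq(\Psi^2\theta+\Psi+\mathcal R\theta)\,Q(f)\preceq\Psi\theta\,Q(f).$$

Together with its transposed version, this bounds the variance of $X$ by $\mathcal O(\Psi\theta)$.

For the jump bound, let $\psi$ be a row or column of $G$. By (4.8), the operator $v\mapsto Q^{-1/2}(|\psi|v)$ has norm $\preceq\theta^{-1/2}$. Taking adjoints gives $\|\psi f\|^2\preceq Q(f)/\theta$. Using (5.6) with the original $f$, we find

$$|\langle g,x\rangle|\preceq\sigma\,Q(g)^{1/2}Q(f)^{1/2}.$$

So the jumps of $X$ are $\mathcal O(\sigma)$.

### 5.4 Initial condition and conclusion

Let $t=0$ and $r(x)=(x-z_0)^{-1}$. In the eigenbasis of $H$,

$$L(g,f)=\sum_{i,j}g_{ji}f_{ij}\int_{\lambda_i}^{\lambda_j}r'(s)\,\overline{r(\lambda_j)}\,ds.$$

Since $[f,g]=0$, we have $\sum_{i,j}g_{ji}f_{ij}(\chi(\lambda_j)-\chi(\lambda_i))=0$ for every function $\chi$. We may therefore replace $\overline{r(\lambda_j)}$ by $\overline{r(\lambda_j)}-\overline{r(s)}$.

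On $[-\varphi^2,\varphi^2]$ we have $r'=-m^2(1+O(\varphi^{-4}))$. The integral thus becomes $\frac12u^2(\lambda_i-\lambda_j)^2(1+O(\varphi^{-4}))$. Also,

$$\sum_{i,j}g_{ji}f_{ij}(\lambda_i-\lambda_j)^2=\sum_{a,b}|H_{ab}|^2(g_a-g_b)(f_a-f_b).$$

By Cauchy–Schwarz and Lemma 4.1(a),

$$\|\Omega^{-1/2}(u^{-2}L-(1-S))\Omega^{-1/2}\|\le O(\varphi^{-4})+\mathcal O(\sigma).$$

Since $\theta\bar P=u^2(1+O(u))$, the same bound holds for $\|X_0\|$.

Finally, $\dot Q=(2+\theta+\Theta)Q$. Lemma 5.1 and (4.1) give

$$\mathcal LX+DX+XD=XQSX+\mathcal O(\Psi^{1/2}\theta),\qquad D=\tfrac12(1+\theta-\Theta).$$

Here $0\le D\le1+\theta$, because $\|\Theta\|\le\theta$. Before $\zeta$, we have $\|XQSX\|\le\varphi^{-3}\theta\|X\|$. Lemma 4.3 with $\lambda=\varphi^{-3}\theta$ and $\epsilon=\mathcal O(\Psi^{1/2})$ proves Proposition 4.4. ∎

## 6. Spreading of the columns: Proof of Proposition 4.5

Let $0\le t<\zeta$. Fix a column $\psi$ of $G$, and put $p=|\psi|^2$ and $\phi=G\tau\psi$. Then

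$$p'-p=-2\operatorname{Re}(\bar\psi\phi)+|\phi|^2,\qquad\mathcal Lp=p+2\operatorname{Re}(\bar\psi\cdot GV\psi)+\int|\phi|^2d\nu.\tag{6.1}$$

Lemma 4.2 gives

$$\|\tau\psi\|\preceq\sigma,\quad\int\|\tau\psi\|^2d\nu\preceq\theta,\quad\|\phi\|^2\preceq\theta\|\tau\psi\|^2,\quad\|S|\phi|^2\|_\infty\preceq\Psi^2\|\tau\psi\|^2.\tag{6.2}$$

By Cauchy–Schwarz, $\|S(\bar\psi w)\|\preceq\Psi\|w\|$ for every vector $w$. Also, $(S(\bar\psi\phi))_x=\langle G^*S^x\psi,\tau\psi\rangle$. Hence (4.5)–(4.7) imply

$$\|G^*S^x\psi\|^2\preceq\Psi\theta(Sp)_x,\qquad\int|(S(\bar\psi\phi))_x|^2d\nu\preceq\Psi^3\theta(Sp)_x.\tag{6.3}$$

**Step 1: an $\ell^2$ bound.** Let $y=Q^{-1/2}Sp$ and $\omega=\sqrt{\mathcal R}+\Psi^{3/2}$. We claim that $\|y\|\preceq\omega$ up to time $\zeta$. At $t=0$ this follows from (4.8), since $\|Sp\|\le\sigma$.

Write $\mathcal Lp=p+\tilde PSp+q$, where

$$q=2\operatorname{Re}(\bar\psi\cdot GV\psi)+(P-\tilde P)Sp+P(\hat p-Sp)+c,\qquad c=\int|\phi|^2d\nu-P\hat p.$$

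Since $\tau\psi$ has at most two nonzero entries, $|c|\le P\hat p$ entrywise. Each of the four terms thus has $\ell^1$ norm $\preceq\theta^2$. After applying $S$, the first two have $\ell^2$ norm $\preceq\Psi^2\theta^{3/2}$, and the third has $\ell^2$ norm $\preceq\sigma\theta^{3/2}$. For the fourth, (4.4) and (4.7) give, for real $g$,

$$|\langle g,c\rangle|\preceq\sum_{a\ne b}S_{ab}|(G^*gG)_{ab}|\big(|\psi_a\psi_b|+\sigma p_a+\sigma p_b\big)\preceq(\Psi\theta^2)^{1/2}\|g\|\,(\Psi^2\theta)^{1/2}.$$

By (4.8), it follows that $\|Q^{-1/2}Sq\|\preceq\omega\theta$. Consequently,

$$\mathcal Ly+\tfrac12(\theta-\Theta)y=SXQy+\mathcal O(\omega\theta),\qquad\|SXQy\|\le\varphi^{-3}\theta\|y\|.$$

For the jumps, (6.1)–(6.3) give

$$\|p'-p\|_1\preceq\theta^{1/2}\|\phi\|,\qquad\|S(p'-p)\|\preceq\Psi\|\phi\|,\qquad\int\|S(p'-p)\|^2d\nu\preceq\Psi^3\theta^2.$$

By (4.8), the jumps of $y$ are $\mathcal O(\Psi\sigma)$ and its variance is $\mathcal O(\omega^2\theta)$. Lemma 4.3 proves the claim. In particular, $\|Sp\|\preceq\omega\theta^{1/2}$.

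**Step 2: an $\ell^\infty$ bound.** Let $F=(Sp)_x/u$. Initially, $F\preceq\sigma^2$. By (4.6), the $x$-th row of $SP$ has entries $\preceq\Psi^2$ and sum $\preceq\theta$. Its $\ell^2$ norm is therefore $\preceq\Psi\theta^{1/2}$. Using (4.5), (6.1), (6.3) and Step 1, we obtain

$$|\mathcal LF|\preceq|\langle G^*S^x\psi,V\psi\rangle|+(SP\hat p)_x\preceq\Psi^{5/2}\theta+\Psi\theta^{1/2}\|Sp\|+\sigma^2\Psi^2\theta\preceq\Psi\omega\theta.$$

By (6.2) and (6.3), the variance of $F$ is $\mathcal O(\Psi^5\theta)$ and its jumps are $\mathcal O(\Psi^2\sigma)$. Lemma 4.3 gives $F\preceq\Psi\omega$. A union bound over $x$ and the column proves Proposition 4.5. ∎

## 7. Proof of the technical lemmas from Section 4

*Proof of Lemma 4.1.* By stationarity, it suffices to consider the single matrix $H$, uniformly along the curve $z_t$.

(a) We use the matrix Bernstein inequality [19]. If the $Z_k$ are independent, centered and Hermitian, with $\|Z_k\|\le b$ and $\|\sum\mathbb EZ_k^2\|\le b^2$, then $\|\sum Z_k\|\le\varphi^2b$ w.v.h.p. It applies to $H$ with $b=1$, and to each $\hat d_{aa}-1$ with $b=\varphi^2\sigma$.

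The last matrix in (a) equals $\frac12\sum_{a<b}(|h_{ab}|^2-1)B_{ab}$, where

$$B_{ab}=S_{ab}\,\Omega^{-1/2}(\mathbf e_a-\mathbf e_b)(\mathbf e_a-\mathbf e_b)^*\Omega^{-1/2}\ge0.$$

We have $\sum B_{ab}\le1$. Also $\|B_{ab}\|\le8\sigma^2$, since $(\Omega^{-1})_{aa}\le2$. So we may take $b=3\varphi^2\sigma$. The bound on $\hat S-S$ follows because $\|\Omega\|\le17$.

(b) This is the usual Schur complement argument [5]. Let $G^{(x)}$ be the resolvent of $H$ with row and column $x$ removed. For $y,a,b\ne x$,

$$G_{xy}=-G_{xx}\sum_{a\ne x}H_{xa}G^{(x)}_{ay},\qquad\frac1{G_{xx}}=H_{xx}-z-\sum_{a,b\ne x}H_{xa}G^{(x)}_{ab}H_{bx},$$

$$G^{(x)}_{ab}=G_{ab}-G_{ax}G_{xb}/G_{xx}=G_{ab}+O(\Lambda^2/|m|).$$

A linear or centered quadratic form in the variables $(h_{xa})_a$ has $L^p$ norm at most $Cp\varphi^2$ times the $\ell^2$ norm of its coefficients [6, Appendix B]. Taking $p$ to be a small multiple of $\varphi^2$, we see that it is w.v.h.p. at most $\varphi^4$ times that norm. A net argument makes this uniform in $z_t$, up to an additive error $1/N$.

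Put $v_x=G_{xx}-m$ and $\omega=(\Upsilon+\sigma^2)^{1/2}+\Lambda^2$. The three identities give

$$|G_{xy}|\lesssim\varphi^4\omega,\qquad\|(1-m^2S)v\|_\infty\lesssim\varphi^4\omega.$$

The matrix $B=(1+m^2S)/2$ is a contraction on $\ell^\infty$. By (2.3), its $\ell^2$ norm is at most $(1-\kappa^2/4)^{1/2}$. Hence $(1-m^2S)^{-1}=\frac12\sum_nB^n$ has $\ell^\infty$ norm $\lesssim\log N$. Thus $\Lambda\lesssim\varphi^5\omega$, and the term $\Lambda^2$ can be absorbed. ∎

*Proof of Lemma 4.2.* Since $\|\Delta\|\le2\varphi S_e^{1/2}$, the Neumann series on $e\times e$ gives the expansion of $\tau$. The bounds on $V$ follow from $\int\Delta^2d\nu=\hat d$.

For $e=\{a,b\}$, we have $(\tau\psi)_a=\Delta_{ab}\psi_b+\mathcal O(S_e(|\psi_a|+|\psi_b|))$. Together with Lemma 4.1(a), this gives (4.5). The Ward identity then gives (4.6).

Finally, $\|G\sqrt{S^x}\|^2=\|\sqrt{S^x}Y\sqrt{S^x}\|\preceq\theta\sigma^2+\Psi\theta$, where the contribution of $Y-\theta$ is estimated in the Hilbert–Schmidt norm. Applying this to each row of $B$ gives the second bound in (4.7). ∎

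*Proof of Lemma 4.3.* Stop the process when a hypothesis first fails. Let $M_t=F_t-F_{t_0}-\int_{t_0}^t\mathcal LF$ be the martingale part of $F$. Let $\tilde M,\tilde J$ be the Hermitian dilations of $M/\epsilon$ and $J/\epsilon$.

We use the argument of Ahlswede and Winter; see [19]. By the Golden–Thompson inequality, and since $e^x\le1+x+x^2$ for $|x|\le1$, the drift of $\operatorname{Tr}e^{\tilde M}$ is

$$\int\operatorname{Tr}\big(e^{\tilde M+\tilde J}-e^{\tilde M}-e^{\tilde M}\tilde J\big)\,d\nu\le\int\operatorname{Tr}\big(e^{\tilde M}\tilde J^2\big)\,d\nu\le(1+\theta)\operatorname{Tr}e^{\tilde M}.$$

So $e^{-\int(1+\theta)}\operatorname{Tr}e^{\tilde M}$ is a supermartingale. By the maximal inequality and (4.1), $\sup\|M\|\le\varphi^2\epsilon$ outside an event of probability $2N^7e^{-\varphi^2}$.

The process $Z=F-M$ is absolutely continuous, and

$$\|\dot Z+D_1Z+ZD_2\|\le\lambda\|F\|+3\varphi^2\epsilon(1+\theta).$$

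The homogeneous equation generates contractions, because $D_1,D_2\ge0$. Duhamel's formula gives $\|F_t\|\le\|F_{t_0}\|+\varphi^4\epsilon+\int_{t_0}^t\lambda\|F\|$. Grönwall's lemma completes the proof. ∎

## 8. Traceless observables: Proof of Theorem 3.2(ii)

### 8.1 Chains with two resolvents

Let $G_1,G_2\in\{G,G^*\}$, with the corresponding $\tau_i$ and $V_i$. For $f\in\mathbb C^N$, consider the chain $A=G_1fG_2$. Let $\mathbf a$ be its diagonal, $\mathfrak a$ the largest modulus of an entry, and $\mathfrak r$ the largest norm of a row or column. Set

$$|A|_S^2=\sum_{x,y}(\delta_{xy}+S_{xy})|A_{xy}|^2,\qquad P^{12}_{xy}=(G_1)_{xy}(G_2)_{yx}.$$

**Lemma 8.1.** *Under the assumptions of Lemma 4.2, for $t\ge0$,*

$$|\mathcal LA-A-\operatorname{diag}(P^{12}S\mathbf a)|_S\preceq\Psi\theta^{1/2}\|A\|_{\rm HS}+\Psi^{1/2}\theta|A|_S,\tag{8.1}$$

$$\int|A'-A|_S^2\,d\nu\preceq\Psi^2(\|A\|_{\rm HS}^2+\theta|A|_S^2),\qquad|A'-A|_S\preceq\sigma(\mathfrak r+\theta^{1/2}\mathfrak a).\tag{8.2}$$

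*Each entry satisfies $|\mathcal LA_{xy}-A_{xy}|\preceq\theta^{1/2}(\Psi\mathfrak r+|A|_S)$. Its variance is $\preceq\Psi^2(\mathfrak r^2+|A|_S^2)$, and its jumps are $\preceq\sigma\mathfrak a$.*

*Proof.* With $T=\int\tau_1A\tau_2\,d\nu$, we have

$$A'-A=-G_1\tau_1A-A\tau_2G_2+G_1\tau_1A\tau_2G_2,$$

$$\mathcal LA=A+G_1V_1A+AV_2G_2+G_1TG_2.$$

Let $A_e=\max_{i,j\in e}|A_{ij}|$, so that $\sum_eS_eA_e^2\lesssim|A|_S^2$. By (4.5) and (4.6), $\int|(G_1\tau_1A)_{xy}|^2d\nu\preceq\Psi^2\|A\mathbf e_y\|^2$. Pointwise,

$$|(G_1\tau_1A)_{xy}|\preceq\sigma\sum_{j\in e}|A_{jy}|,\qquad|(G_1\tau_1A\tau_2G_2)_{xy}|\preceq S_eA_e\sum_{j\in e}|(G_2)_{jy}|.$$

The term $A\tau_2G_2$ is symmetric to $G_1\tau_1A$. These estimates give all the variance and jump bounds.

For the drift, note that $|G_1B|_S+|BG_2|_S\preceq\theta^{1/2}\|B\|_{\rm HS}$ for every $B$. Together with $\|V\|\preceq\Psi$, this controls the terms with $V_i$ in (8.1). Their entries are $\preceq\Psi\theta^{1/2}\mathfrak r$.

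Split $T$ into its diagonal part $T^d$ and its off-diagonal part $T^o$. By (4.4) and Lemma 4.1(a),

$$\|T^d-\operatorname{diag}(S\mathbf a)\|_{\rm HS}\preceq\sigma|A|_S,\qquad|T^o_{ab}|\preceq S_{ab}A_{\{a,b\}}.$$

Applying (4.7) to each column gives $\|G_1T^o\|_{\rm HS}^2\preceq\Psi\theta|A|_S^2$. Hence $|G_1T^oG_2|_S\preceq\Psi^{1/2}\theta|A|_S$. By (4.7), the off-diagonal part of $G_1T^dG_2$ obeys the same bound. Its diagonal equals $P^{12}S\mathbf a$ up to $\mathcal O(\sigma\theta|A|_S)$ in $\ell^2$, since $\|P^{12}\|\preceq\theta$. This proves (8.1).

Finally, each row of $G_1T$ has norm $\preceq|A|_S$. So the entries of $G_1TG_2$ are $\preceq\theta^{1/2}|A|_S$. ∎

**Lemma 8.2.** *Let $K_{xy}=G_{xy}G_{yx}$. If $C_0$ is large enough, then w.v.h.p. $\|K\|\lesssim1+\varphi^{-3}\theta$ for all $z$ as in Theorem 3.1.*

*Proof.* Use the flow of Section 4, along which $\Lambda\le\Psi$. The matrix $\bar K=m^2(1-m^2S)^{-1}$ solves $\dot{\bar K}=\bar K+\bar KS\bar K$, and $\|\bar K\|\lesssim u$ by (2.3). Put $Z=(K-\bar K)/\theta$. By (4.3) and the Schur product inequality, $\|Z_0\|\lesssim\varphi^{-4}$.

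For a unit vector $f$, the diagonal of $A=GfG$ is $Kf$. Moreover, $\|A\|_{\rm HS}\preceq\theta^{3/2}$, $|A|_S+\mathfrak r\preceq\theta$ and $\mathfrak a\preceq\theta^{1/2}$. Lemma 8.1 gives

$$\mathcal LZ+\theta Z=\bar KSZ+ZS\bar K+\theta ZSZ+\mathcal O(\Psi^{1/2}\theta).$$

Since $K=K^T$, it also bounds the variance of $Z$ by $\mathcal O(\Psi^2\theta)$ and its jumps by $\mathcal O(\sigma)$. As long as $\|Z\|\le\varphi^{-3}$, Lemma 4.3 applies with $\lambda=O(u)+\varphi^{-3}\theta$ and yields $\|Z\|\lesssim\varphi^{-4}$. This bound therefore persists up to $t_*$. A net argument gives uniformity in $z$. ∎

### 8.2 The bootstrap

By linearity and scaling, it suffices to treat a real observable $f$ with

$$\textstyle\sum_xf_x=0,\qquad\|f\|_1\le2N,\qquad\|f\|_\infty\le2NR.$$

Fix $E\in I_\kappa$, and put

$$\epsilon=\varphi^{-C_2},\qquad z_*=E+\frac i{N\epsilon^4},\qquad\mathcal K=\frac{N\sqrt R}\epsilon.$$

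We choose first $C_2$ and then $C'$ large. Define $t_1<t_*$ by $\theta_{t_1}=NR$. Then $t_*-t_1\le\log(1/u_{t_1})\le1/(NR)$.

For $t\in[t_1,t_*]$ we have $z_t\in\mathbb D_{\kappa/2}$, and $\mathcal R(z_t)\le2\theta/N$ by (2.2). By stationarity, Theorem 3.1 and Lemma 8.2 hold at all these times simultaneously. In particular, Lemmas 4.2 and 8.1 apply with

$$\Psi=\Psi_t=\varphi^{C_1}(2\theta_t/N)^{1/2}\preceq\epsilon^2.$$

Let $B=f(\operatorname{Im}G)f\ge0$. For $G_2\in\{G,G^*\}$, let $\mathsf C=G_2^*BG_2$. Finally, let $\mathcal Q=\operatorname{Tr}(B\operatorname{Im}G)$. Start at $t_1$ and stop when one of the following bounds fails, for any choice of $G_1,G_2$:

$$|A|_S\le\theta^{1/2}\mathcal K,\qquad|\operatorname{Tr}fG|\le\mathcal K,\qquad\mathfrak a\le\mathcal K,\qquad\max_x\mathsf C_{xx}\le\mathcal K^2,\qquad\mathcal Q\le\mathcal K^2.\tag{8.3}$$

At $t_1$ we have $\Psi^2\preceq R$. Hence $\sum_w|f_w||\psi_w|^2\preceq NR$ for each row or column $\psi$ of $G$. It follows that

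$$\mathfrak a\preceq NR,\qquad|\operatorname{Tr}fG|\preceq N\sqrt R,\qquad\big\||f|^{1/2}\operatorname{Im}G\,|f|^{1/2}\big\|_{\rm HS}\preceq N\sqrt R.$$

Since $|A|_S\le\sqrt{2N}\,\mathfrak a$, all five bounds hold at $t_1$ with an additional factor $\mathcal O(\epsilon)$.

Before the stopping time, the Ward identity gives

$$\|A\|_{\rm HS}\preceq\theta\mathcal K,\qquad\mathfrak r\preceq\theta^{1/2}\mathcal K,\qquad\operatorname{Tr}\mathsf C\preceq\theta\mathcal K^2.\tag{8.4}$$

We now improve the five bounds in turn, each time using Lemma 4.3.

**First bound.** If $G_1\ne G_2$, then $P^{12}\in\{P,P^T\}$ and $|\sum_x\mathbf a_x|=|\operatorname{Tr}fY|\preceq\theta\mathcal K$. If $G_1=G_2$, we use Lemma 8.2. In both cases, by Theorem 3.1 and (2.2),

$$\|P^{12}S\mathbf a\|\le O(NR+\varphi^{-3}\theta)\|\mathbf a\|+\mathcal O(\theta^2N^{-1/2}\mathcal K).$$

Regard $F=\theta^{-1/2}A$ as a vector with norm $|\cdot|_S$. Take $D_1=(1+\theta)/2$, $D_2=0$ and $\lambda=O(NR+\varphi^{-3}\theta)$, so that $\int\lambda\lesssim1$. By (8.1), (8.2) and (8.4), the remaining drift is $\mathcal O(\epsilon\theta\mathcal K)$, the variance is $\mathcal O(\Psi^2\theta\mathcal K^2)$, and the jumps are $\mathcal O(\sigma\mathcal K)$. Thus $|A|_S\preceq\epsilon\theta^{1/2}\mathcal K$.

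**Second bound.** With $A=GfG$, the drift of $\operatorname{Tr}fG$ is $\frac12\operatorname{Tr}fG+\operatorname{Tr}VA$, and

$$|\operatorname{Tr}VA|\preceq\Psi\sqrt N|A|_S\preceq\epsilon\theta\mathcal K.$$

Its jumps are $-\operatorname{Tr}\tau A=\mathcal O(\sigma\mathcal K)$, and its variance is $\preceq|A|_S^2$. Thus $|\operatorname{Tr}fG|\preceq\epsilon\mathcal K$.

**Third bound.** The last part of Lemma 8.1 and the improved first bound give $\mathfrak a\preceq\epsilon\mathcal K$.

**Fourth bound.** Put $\psi=G_2\mathbf e_x$, $\chi=\tau_2\psi$, $A=GfG_2$ and $\tilde A=G^*fG_2$. With $w=\mathbf e_x-\chi$,

$$\mathsf C'_{xx}=\langle w,\mathsf Cw\rangle-\operatorname{Im}\langle\tilde Aw,\tau Aw\rangle=\mathsf C_{xx}-2\operatorname{Re}\langle\mathsf C\mathbf e_x,\chi\rangle-\operatorname{Im}\langle\tilde A\mathbf e_x,\tau A\mathbf e_x\rangle+q,$$

where the second equality defines $q$. We have $|q|\preceq\sigma^2\mathcal K^2$. By (4.6) and Cauchy–Schwarz,

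$$\int|q|\,d\nu\preceq\Psi^2\operatorname{Tr}\mathsf C+\mathfrak a\,\theta^{1/2}\mathfrak r+\sigma\theta\mathfrak a^2\preceq\epsilon\theta\mathcal K^2.$$

Since $\mathsf C\ge0$, we also have $\|\mathsf C\mathbf e_x\|^2\le\mathsf C_{xx}\operatorname{Tr}\mathsf C\preceq\theta\mathcal K^4$. Therefore

$$\mathcal L\mathsf C_{xx}-\tfrac32\mathsf C_{xx}=2\operatorname{Re}\langle\mathsf C\mathbf e_x,V_2\psi\rangle+\operatorname{Im}\langle\tilde A\mathbf e_x,VA\mathbf e_x\rangle+\int q\,d\nu=\mathcal O(\epsilon\theta\mathcal K^2).$$

The variance is $\preceq\Psi^2\theta\mathcal K^4+\mathfrak a^2\mathfrak r^2\preceq\epsilon^2\theta\mathcal K^4$, and the jumps are $\preceq\sigma\mathcal K^2$. Thus $\mathsf C_{xx}\preceq\epsilon\mathcal K^2$.

**Fifth bound.** We have

$$\mathcal Q'-\mathcal Q=-2\operatorname{Im}\operatorname{Tr}(\tau GBG)+q,\qquad q=\operatorname{Tr}\big(f\operatorname{Im}(G\tau G)\big)^2.$$

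Here $|q|\preceq S_e\max A_e^2$, with the maximum taken over the four chains. Hence

$$|\mathcal L\mathcal Q-\mathcal Q|\preceq\|V\|\operatorname{Tr}\mathsf C+\max|A|_S^2\preceq\epsilon^2\theta\mathcal K^2.$$

Moreover, $|(GBG)_{ij}|^2\le(GBG^*)_{ii}(G^*BG)_{jj}$. By the improved fourth bound and (8.4), the variance is $\preceq\epsilon\theta\mathcal K^4$ and the jumps are $\preceq\sigma\mathcal K^2$. Thus $\mathcal Q\preceq\epsilon^{1/2}\mathcal K^2$.

For large $C_2$, all five bounds are improved by a factor of two, so (8.3) holds at $t_*$. As in [7, 8], we conclude by spectral decomposition. If $|\lambda_i-E|\le\eta=\operatorname{Im}z_*$, then

$$|\langle\mathbf u_i,f\mathbf u_j\rangle|^2\lesssim\big(\eta^2+|\lambda_i-\lambda_j|^2\big)\mathcal Q\lesssim\epsilon^{-10}\big(1+N|\lambda_i-\lambda_j|\big)^2R.$$

A union bound over an $N^{-1}$-net of energies proves Theorem 3.2(ii). ∎

## 9. Wigner–Dyson universality

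We prove Theorem 3.3. Using quantum unique ergodicity to replace $S$ by a flat profile is an idea from [21]. Here we apply it within the loop equations.

Put $z(w)=E+w/(N\rho)$ and

$$s(w)=\frac{\langle G(z(w))\rangle+E/2}\rho=\frac E{2\rho}+\sum_i\frac1{N\rho(\lambda_i-E)-w}.$$

Given $w_1,\dots,w_p$, let $F=\prod_{j\ge2}s(w_j)$, and let $F_j$ be this product without its $j$-th factor. Set $\mathsf s=\max_j|s(w_j)|$.

We use [1, Theorem 1.9] in the following form. For $\beta\in\{1,2\}$, the poles of $s$ converge in distribution to $\mathrm{Sine}_\beta$ if, for every $p\ge1$ and uniformly for the $w_j$ in compact subsets of $\mathbb C\setminus\mathbb R$,

$$\mathbb E\Big[\Big(\tfrac{2-\beta}\beta s'(w_1)+s(w_1)^2+1\Big)F+\frac2\beta\sum_{j\ge2}\partial_{w_j}\frac{s(w_1)-s(w_j)}{w_1-w_j}\,F_j\Big]=o(1)\big(1+\mathbb E\,\mathsf s^{p+1}\big).\tag{9.1}$$

The integrability required there is automatic, since $|s(w)|\lesssim N$.

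**Step 1: the resolvent on the microscopic scale.** Let $G_j=G(z(w_j))$ and $k=R^{-1/8}$. Let $J$ be the set of indices $i$ with $|\lambda_i-E|\le k^2/N$. We claim that, w.v.h.p., each of the matrices $G_j$ and $N^{-1}G_j^2$ has the form

$$c+\sum_{i\in J}c_i\mathbf u_i\mathbf u_i^*+\mathcal E,\qquad|c|\le1,\quad\sum_{i\in J}|c_i|\preceq N,\quad\max_{a,b}|\mathcal E_{ab}|\preceq k^{-1/2}.\tag{9.2}$$

By Theorem 3.1, the spectral measure of every coordinate vector gives mass $\lesssim\max(r,\varphi^{C_0}/N)$ to $[E-r,E+r]$. A dyadic decomposition gives

$$\sum_{i\in J}\frac1{|\lambda_i-z(w_j)|}\preceq N,\qquad\sum_{i\notin J}\frac{|\mathbf u_i(a)\mathbf u_i(b)|}{|\lambda_i-E|^2}\lesssim\frac N{k^2}.$$

This proves (9.2) for $N^{-1}G_j^2$. For $G_j$, let $\tilde z=E+ik/N$ and write

$$G_j=G(\tilde z)+(z(w_j)-\tilde z)\,G_jG(\tilde z).$$

Apply Theorem 3.1 to the first term and the two displayed bounds to the second. This proves the claim. In particular, by Theorem 3.2(i), all entries of $G_j$ and $N^{-1}G_j^2$ are $\mathcal O(1)$.

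**Step 2: flattening the profile.** Let $\mathring S_{ab}=S_{ab}-1/N$. For any two matrices $M,\tilde M$ of the form (9.2),

$$\Big|\frac1N\sum_{a,b}\mathring S_{ab}M_{aa}\tilde M_{bb}\Big|+\Big|\frac1N\sum_{a,b}\mathring S_{ab}M_{ab}\tilde M_{ba}\Big|\preceq k^{-1/2}+\sigma^2+k^2\sqrt R\preceq R^{1/16}.\tag{9.3}$$

Indeed, the terms containing $\mathcal E$ contribute $\mathcal O(k^{-1/2})$. The scalar parts drop out of the first sum and contribute $\mathcal O(\sigma^2)$ to the second. In the remaining terms, summation over $a$ produces overlaps $\langle\mathbf u_i,(S^b-1/N)\mathbf u_l\rangle$ with $i,l\in J$. Since $\|S^b\|_R\le2/N$, Theorem 3.2(ii) bounds these by $\mathcal O(k^2\sqrt R/N)$. Summing over $b$ and the eigenvalue indices gives (9.3).

**Step 3: integration by parts.** We start from

$$\mathbb E\big[(1+z(w_1)\langle G_1\rangle)F\big]=\frac1N\sum_{a,b}\mathbb E\big[H_{ab}(G_1)_{ba}F\big].$$

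Taylor expand $(G_1)_{ba}F$ to first order in $H_{ab}$ and its conjugate. By (4.2), changing one entry preserves the entrywise bounds of Step 1, and changes each $s(w_j)$ by $\mathcal O(\sigma)$. So the second derivatives of $(G_1)_{ba}F$ are $\preceq(1+\mathsf s)^{p-1}$, uniformly in the value of that entry. The implicit power of $\varphi$ does not depend on $p$. On the exceptional event we use $\|G_j\|\lesssim N$.

Since $N^{-1}\sum_{a,b}S_{ab}^{3/2}\le\sigma$, we obtain

$$\begin{aligned}&\mathbb E\Big[\Big(1+E\langle G_1\rangle+\frac1N\sum_{a,b}S_{ab}\Big((G_1)_{aa}(G_1)_{bb}+\tfrac{2-\beta}\beta(G_1)_{ab}(G_1)_{ba}\Big)\Big)F\Big]\\&\qquad+\frac2{\beta\rho N^2}\sum_{j\ge2}\sum_{a,b}S_{ab}\,\mathbb E\big[(G_1)_{ba}(G_j^2)_{ab}F_j\big]=\mathcal O(\sigma)\,\mathbb E(1+\mathsf s)^{p-1}.\end{aligned}$$

For $\beta=1$, the error includes the double counting of the terms $a=b$.

By (9.3), we may replace $S_{ab}$ by $1/N$, at the cost of replacing $\sigma$ by $R^{1/16}$. We then use the identities

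$$1+E\langle G_1\rangle+\langle G_1\rangle^2=\rho^2(s(w_1)^2+1),\qquad\frac{\operatorname{Tr}G_1^2}{N^2}=\rho^2s'(w_1),$$

$$\frac{\operatorname{Tr}G_1G_j^2}{\rho N^3}=\rho^2\,\partial_{w_j}\frac{s(w_1)-s(w_j)}{w_1-w_j}.$$

They turn the left-hand side into $\rho^2$ times that of (9.1). For $C''$ large, $\mathcal O(R^{1/16})=o(1)$. This proves (9.1), and hence Theorem 3.3. ∎

## 10. Resistance estimates: Proof of Proposition 2.3

Let $\mu=\Pi S\mathbf e_x$. Then $\Gamma_{xx}=\langle\mu,(1-S)^{-1}\mu\rangle$ and $\|\mu\|^2\le\sigma^2$. This proves (iii).

The form $\langle f,(1-S)f\rangle=\frac12\sum_{x,y}S_{xy}(f_x-f_y)^2$ is monotone in the entries of $S$. Under the assumptions of (i) or (ii), it therefore dominates a translation-invariant form whose Fourier symbol is $\gtrsim\min(1,(W|p|)^\alpha)$ for $p\in[-\pi,\pi]^d$. In case (i), $\alpha=2$. Since $|\hat\mu(p)|\le1$, Parseval's identity gives

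$$\Gamma_{xx}\lesssim W^{-d}+\frac1N\sum_{\substack{p\in(2\pi/n)\mathbb Z^d\\0<|p|\le1/W}}(W|p|)^{-\alpha}.$$

Evaluating the sum gives the stated bounds on $R$.

Finally, partition the torus into boxes $\mathcal B$ with side lengths between $W/2$ and $W$. On each box, $\sum_{x,y\in\mathcal B}(f_x+f_y)^2\ge2|\mathcal B|\sum_{x\in\mathcal B}f_x^2$. Hence

$$\langle f,(1+S)f\rangle=\frac12\sum_{x,y}S_{xy}(f_x+f_y)^2\gtrsim\|f\|^2,$$

that is, $1+\lambda_-\gtrsim1$. ∎
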